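\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\renewcommand{\H}{\mathbb H}
\newcommand{\X}{\mathsf X}
\newcommand{\T}{\mathsf T}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Ad}{\operatorname{Ad}}
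\renewcommand{\Im}{\operatorname{Im}}

\title[Orbits of carpet groups]{Orbits of Sierpi\'nski carpet groups on hyperbolic 3-manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga_1<\PSL_2(\C)$ be a geometrically finite group whose limit set $\La_1$ is a Sierpi\'nski carpet, and let $\Ga_2$ be a finitely generated Kleinian group whose limit set $\La_2$ is connected and is not a circle. We prove that, in the open set of $g$ for which $g\La_2$ crosses $\La_1$, every double coset $\Ga_1g\Ga_2$ is closed or dense. When both groups are geometrically finite with round carpets as limit sets, we classify the closures of all double cosets. For these groups, this extends to infinite volume the orbit closure theorem of Benoist--Quint, in which $\Ga_2$ is a lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\PSL_2(\C)$, and let $\Ga_1,\Ga_2<G$ be \emph{Kleinian groups}, by which we mean torsion-free, non-elementary discrete subgroups. Then $\Ga_1$ acts on $G/\Ga_2$, the frame bundle of the hyperbolic 3-manifold $\Ga_2\ba\H^3$, and its orbits correspond to the double cosets $\Ga_1g\Ga_2$. Suppose that $\Ga_1$ is Zariski dense and $\Ga_2$ is a lattice. Answering a question of Margulis \cite{Ma00} and Shah \cite{Sh98}, Benoist--Quint \cite{BQ} proved that every orbit is then finite or dense. Topological proofs for cocompact $\Ga_2$ were found by Benoist--Oh \cite{BO16} for surfaces and by Lee--Oh \cite{LO19} in all dimensions.

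We study the same question when \emph{neither} group is a lattice. To our knowledge, no closed or dense dichotomy was known for such a pair. The answer now depends on the relative position of the limit sets $\La_1,\La_2\subset\widehat\C$. If $\La_1\cap g\La_2=\emptyset$, then $\Ga_1g\Ga_2$ is closed for a trivial reason, so the problem concerns the closed set
$$G_\La:=\{g\in G:\La_1\cap g\La_2\neq\emptyset\}.$$

We call $\La_1$ a \emph{Sierpi\'nski carpet} if its complement is a dense union of infinitely many Jordan domains with disjoint closures and with diameters tending to $0$. These domains are its \emph{holes}, and the carpet is \emph{round} if they are round disks. For instance, a convex cocompact acylindrical 3-manifold of infinite volume has a carpet as its limit set. When $\La_1$ is a carpet and $\La_2$ is connected, we say that $g\La_2$ \emph{crosses} $\La_1$ if it is not contained in the closure of a hole. The set
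$$G^*:=\{g\in G:g\La_2\text{ crosses }\La_1\}$$
is open in $G$ and dense in $G_\La$ (Lemma \ref{lem.open}). Our main result is the following:

\begin{theorem}\label{thm.main}
Let $\Ga_1$ be a geometrically finite Kleinian group whose limit set is a Sierpi\'nski carpet. Let $\Ga_2$ be a finitely generated Kleinian group whose limit set is connected and is not a round circle. For any $g\in G^*$, exactly one of the following holds:
\begin{enumerate}
\item $\Ga_1g\Ga_2$ is closed and discrete in $G^*$, and $\Ga_1\cap g\Ga_2g^{-1}$ is non-elementary.
\item $\ov{\Ga_1g\Ga_2}=G_\La$.
\end{enumerate}
Moreover, (1) occurs for at most countably many $g$.
\end{theorem}

The group $\Ga_2$ may have cusps of either rank and degenerate ends, with no lower bound on the injectivity radius. If $\La_2=\widehat\C$, then $G^*=G$, and we obtain the dichotomy of Benoist--Quint on a whole frame bundle of possibly infinite volume:

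\begin{corollary}\label{cor.full}
Let $\Ga_1$ be as in Theorem \ref{thm.main}, and let $\Ga_2$ be a finitely generated Kleinian group with $\La_2=\widehat\C$, for example a doubly degenerate surface group. Then every $\Ga_1$-orbit in $G/\Ga_2$ is closed or dense.
\end{corollary}

For thin groups, the theorem says that every irrational double coset in $G^*$ is dense:

\begin{corollary}\label{cor.arith}
In Theorem \ref{thm.main}, suppose that $\Ga_1$ and $\Ga_2$ lie in an arithmetic lattice $\Ga_0$. For $g\in G^*$, we have $\ov{\Ga_1g\Ga_2}=G_\La$ if and only if $g$ does not commensurate $\Ga_0$.
\end{corollary}

For round carpets, we describe the closure of every double coset. Let $H=\PSL_2(\R)$ and $\widehat\R=\R\cup\{\infty\}$, and let $n_w\in G$ be the translation $z\mapsto z+w$.

\begin{theorem}\label{thm.round}
Let $\Ga_1$ and $\Ga_2$ be geometrically finite Kleinian groups whose limit sets are round Sierpi\'nski carpets. For any $g\in G$, one of the following holds:
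\begin{enumerate}
\item $\Ga_1g\Ga_2$ is closed in $G$.
\item $\ov{\Ga_1g\Ga_2}=\Ga_1g_1Sg_2^{-1}\Ga_2$, where $g_j\widehat\R$ bounds a hole of $\La_j$ for $j=1,2$, and $S$ is one of
$$H,\qquad \{e\}\cup\{hn_wh^{-1}:h\in H\}\ \text{ with }\Im w>0,\qquad H\cup Hn_iH.$$
\item $\ov{\Ga_1g\Ga_2}=G_\La$.
\end{enumerate}
Case (2) occurs only for $g\in G_\La-G^*$.
\end{theorem}

\subsection*{Diagonal actions on products of frame bundles}
We deduce Theorem \ref{thm.main} from a Ratner-type theorem for the diagonal subgroup $\Delta(G)=\{(h,h):h\in G\}$ acting on
$$\X:=(\Ga_1\ba G)\times(\Ga_2\ba G).$$
The orbit of $[g_1,g_2]\in\X$ corresponds to the double coset of $g_1g_2^{-1}$. Let $\X^*\subset\X_\La$ be the subsets of $\X$ corresponding to $G^*\subset G_\La$.

\begin{theorem}\label{thm.diag}
Let $\Ga_1$ and $\Ga_2$ be as in Theorem \ref{thm.main}. For any closed $\Delta(G)$-invariant subset $X\subset\X$, one of the following holds:
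\begin{enumerate}
\item $X\cap\X^*$ is a finite union of orbits, each closed in $\X^*$.
\item $X\supset\X_\La$.
\end{enumerate}
\end{theorem}

In particular, any infinite sequence of distinct closed orbits in $\X^*$ becomes dense in $\X_\La$. Note that $\X$ is a homogeneous space of a group of real rank two. Orbit closure rigidity can fail in higher rank and infinite volume, as Dey--Oh showed \cite{DO}.

\begin{remark}
Round circles must be excluded in Theorem \ref{thm.main}. Suppose that $\Ga_2<H$ is a cocompact lattice and that $g\in G^*$ defines a closed geodesic plane in $\Ga_1\ba\H^3$ (see \cite{MMO17} for examples). For $h\in H$, the double coset $\Ga_1gh\Ga_2$ lies in $\Ga_1gH$ and so is not dense. By Lemma \ref{lem.stab}, it is closed in $G^*$ for only countably many $h$.
\end{remark}

\subsection*{On the proof}
We follow the strategy that Kim--Lee \cite{KL} use for horocycles, which comes from McMullen--Mohammadi--Oh \cite{MMO16,MMO17} and Margulis \cite{Ma89}. Thick recurrence to a compact set and unipotent blowup force a relatively minimal set to be scattered along a one-parameter semigroup \cite[Lemma 9.7]{KL}. The scattered set is then expanded until it contains a horosphere. Our proof has three steps.

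The first step is recurrence (Theorem \ref{thm.rec}). If $\Ga_2$ is a cocompact lattice, only the first factor of $\X$ has to return to a compact set. Here both factors must return at the same times. We say that a hole \emph{captures} a vertex of the Cayley graph of $g\Ga_2g^{-1}$ if, seen from that vertex, $g\La_2$ almost lies in the hole. Adjacent vertices cannot be captured by different holes. From this we construct a quasi-isometrically embedded tree of uncaptured vertices that stays out of the deep parts of the cusps.

The second step is unipotent blowup for the diagonal horospherical group. It shows that an invariant closed subset of $G$ with an accumulation point in $G^*$ contains a curve (Proposition \ref{prop.curve}). Given the recurrence, this is the argument of Lee--Oh \cite{LO19}.

The third step shows that the translates of a curve through $G^*$ are dense (Theorem \ref{thm.curve}). Lee--Oh obtain the corresponding statement from Shah's equidistribution theorem \cite{Sh09}, which needs a lattice. We instead expand the curve to a horocycle and scatter this horocycle in the first factor alone. The result is a two-parameter family, which expands to a horosphere.

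\subsection*{Geodesic planes and joinings}
Replacing $\Ga_2$ by $H$ gives the problem of closures of geodesic planes. For acylindrical manifolds it was solved by McMullen--Mohammadi--Oh \cite{MMO17,MMO22} and Benoist--Oh \cite{BO22}; see \cite{LO24} for higher dimensions and \cite{Mi} for invariant measures. Theorem \ref{thm.main} is the analogue in which the circle is replaced by a connected limit set and the Lie group $H$ by a discrete group. Measurable joinings of horospherical flows on $\X$ were classified for geometrically finite groups by Mohammadi--Oh \cite{MO}.

\subsection*{Open question}
Our method needs one limit set to be a carpet and the other to be connected. We do not know whether a similar dichotomy holds when both are Apollonian gaskets. The related problem for geodesic planes is also open \cite{Oh,Mi}.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{sec.not} sets up notation, and Section \ref{sec.carpet} treats the geometry of carpets.
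\item Recurrence is established in Section \ref{sec.rec}.
\item Section \ref{sec.blow} contains the unipotent blowup, and Section \ref{sec.exp} the expansion of curves.
\item Theorems \ref{thm.main} and \ref{thm.diag} are proved in Section \ref{sec.dich}, and Theorem \ref{thm.round} in Section \ref{sec.round}.
\end{itemize}

\section{Subgroups of $\PSL_2(\C)$ and double cosets}\label{sec.not}

In the upper half-space model $\H^3=\C\times(0,\infty)$, let $o=(0,1)$ and let $K$ be its stabilizer in $G$. We write $a_t(z)=e^tz$ and $n_w(z)=z+w$, with $u_t=n_t$ for real $t$, and set
$$\begin{gathered}
A=\{a_t:t\in\R\},\quad M=\{z\mapsto e^{i\theta}z:\theta\in\R\},\quad N=\{n_w:w\in\C\},\\
U=\{u_t:t\in\R\},\quad V=\{n_{it}:t\in\R\}.
\end{gathered}$$
For $h\in G$, we put $\Delta(h)=(h,h)$.

Throughout, $\Ga_1$ is geometrically finite, $\La_1$ is a carpet, $\Ga_2$ is finitely generated, and $\La_2$ is connected. The assumption that $\La_2$ is not a circle is made only where stated.

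\subsection*{Frames and limit sets}
For $x=\Ga_jh\in\Ga_j\ba G$, let $\La_j(x):=h^{-1}\La_j$. This set depends continuously on $x$, and $\La_j(xh')=h'^{-1}\La_j(x)$. The fixed points of loxodromic elements of $h^{-1}\Ga_jh$ are dense in $\La_j(x)$; we call them \emph{loxodromic points}. The set $\{xa_{-s}:s\ge0\}$ is bounded if $0$ is a loxodromic point. Conversely, if it is bounded, then $0\in\La_j(x)$.

For $x=(x_1,x_2)\in\X$, we write $\La_j(x)=\La_j(x_j)$. Thus $x\in\X^*$ if and only if $\La_2(x)$ crosses $\La_1(x)$. A subset $E\subset G$ is called \emph{invariant} if $\Ga_1E\Ga_2=E$. The assignment
$$E\mapsto\{[g_1,g_2]\in\X:g_1g_2^{-1}\in E\}$$
is a bijection onto the $\Delta(G)$-invariant subsets of $\X$, and it commutes with taking closures.

We use the following theorem on horospheres; see also \cite[Lemma 5.1]{KL}.

\begin{theorem}[Ferte \cite{Fe}]\label{thm.ferte}
Let $\Ga$ be a Kleinian group whose limit set $\La$ is not contained in a circle. If $x\in\Ga\ba G$ and $xA$ is bounded, then $\ov{xN}=\{\Ga h:h(\infty)\in\La\}$.
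\end{theorem}

\subsection*{Visual metrics}
For $p\in\H^3$ and $\xi,\eta\in\widehat\C$, let $d_p(\xi,\eta):=2\sin(\angle_p(\xi,\eta)/2)$. We denote by $\diam_p$ the associated diameter. One has $d_p\le e^{d(p,q)}d_q$. In the unit ball model centered at $p$, the metric $d_p$ is the Euclidean distance, and
\begin{equation}\label{eq.visual}
d_q(\xi,\eta)=\frac{(1-|q|^2)\,|\xi-\eta|}{|q-\xi|\,|q-\eta|}.
\end{equation}
A lower bound on the $d_p$-diameter of a set gives an upper bound on the distance from $p$ to its convex hull.

\subsection*{Cusps}
Fix a $\Ga_1$-invariant family of disjoint horoballs, one at each parabolic fixed point. Let $\dep(p)$ be the distance from $p$ to the complement of their union. By geometric finiteness, for each $R>0$ the set
\begin{equation}\label{eq.thick}
\{p\in\H^3:d(p,\hull\La_1)\le R,\ \dep(p)\le R\}
\end{equation}
is compact modulo $\Ga_1$.

\section{Sierpi\'nski limit sets}\label{sec.carpet}

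In this section, a hole means a hole of $\La_1$.

\begin{lemma}\label{lem.open}
The set $G^*$ is open in $G$, and it is a dense subset of $G_\La$.
\end{lemma}

\begin{proof}
A connected set that misses $\La_1$ lies in a hole, so $G^*\subset G_\La$. For $g'$ near a given $g$, only finitely many holes are large enough for their closures to contain $g'\La_2$. Hence $G^*$ is open.

If $g\in G_\La-G^*$, then $g\La_2\subset\ov B$ for a hole $B$, and $g\La_2$ meets the Jordan curve $\partial B$. An arbitrarily small perturbation $g'$ of $g$ moves a point of $g\La_2$ out of $\ov B$. The other large holes are at positive distance from $\ov B$, so $g'\in G^*$.
\end{proof}

The next lemma is a form of the positive modulus property of \cite{MMO22,BO22}. We include a proof.

\begin{lemma}\label{lem.sep}
There exists $c\in(0,1]$ such that, for any $p\in\H^3$ and distinct holes $B,B'$,
$$d_p(B,B')\ge c\min(\diam_pB,\diam_pB').$$
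\end{lemma}

\begin{proof}
Otherwise there are $p_n$ and $B_n\ne B_n'$ with $d_{p_n}(B_n,B_n')\le r_n/n$, where $r_n$ is the smaller of the two diameters. In the ball model centered at $p_n$, let $\xi\in\ov{B_n}$ and $\xi'\in\ov{B_n'}$ realize the distance, and set $q_n=(1-r_n/4)\xi$. By \eqref{eq.visual}, $d_{q_n}(\xi,\xi')\le8/n$, and $d_{q_n}(\xi,\zeta)\ge1/2$ whenever $|\zeta-\xi|\ge r_n/4$. Both closed holes contain such a point $\zeta$. So for large $n$, both holes have $d_{q_n}$-diameter at least $1/3$, while their $d_{q_n}$-distance tends to $0$.

If $\La_1$ lies in a small ball, then so do all holes but one. Hence $\diam_{q_n}\La_1\ge1/7$, and $q_n$ stays at bounded distance from $\hull\La_1$. After translating by $\Ga_1$ and passing to a subsequence, either $q_n$ converges in $\H^3$, or $q_n$ lies in a fixed horoball and $\dep(q_n)\to\infty$. The first case is impossible, since there are only finitely many holes of a given size and their closures are disjoint.

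In the second case, place the base point of the horoball at $\infty$, so that $q_n=(z_n,t_n)$ with $t_n\to\infty$. The translations in $\Ga_1$ act cocompactly on $\La_1\cap\C$. Hence every hole has a translate whose closure meets a fixed compact subset of $\C$. At most one hole has $\infty$ in its closure. The others have uniformly bounded Euclidean diameters, since spherical diameters of holes tend to $0$. As $d_{q_n}(z,z')\le2|z-z'|/t_n$, for large $n$ at most one hole has $d_{q_n}$-diameter at least $1/3$. This is a contradiction.
\end{proof}

\begin{definition}
A continuum $J\subset\widehat\C$ is \emph{$\theta$-free at $p$} if $\diam_pJ\ge\theta$ and, for every hole $B$, some point of $J$ has $d_p$-distance at least $\theta$ from $B$.
\end{definition}

\begin{lemma}\label{lem.avoid}
Let $J$ be $\theta$-free at $p$, let $f\in\widehat\C$, and let $0<\rho\le c\theta/50$.
\begin{enumerate}
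\item There is $\xi\in J$ such that $d_p(\xi,f)\ge3\rho$, and $d_p(\xi,B)\ge c\rho/3$ for every hole $B$ with $\diam_pB\ge\rho$.
\item Some subcontinuum of $J$ is $(c\rho/3)$-free at $p$ and has $d_p$-distance at least $\rho$ from $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
All distances are measured in $d_p$. For each hole $B$ of diameter at least $\rho$, let $O_B$ be its open $(c\rho/3)$-neighborhood. These sets are pairwise disjoint by Lemma \ref{lem.sep}. Let $O$ be the open ball of radius $3\rho$ about $f$, and let $O'$ be the union of $O$ and those $O_B$ that meet it.

If (1) fails, then the connected set $J$ lies in $O'$ or in a single $O_B$. The latter contradicts freeness, so $J\subset O'$. Any two holes contributing to $O'$ are within $7\rho$ of each other. By Lemma \ref{lem.sep}, all of them have diameter at most $7\rho/c$, with at most one exception $B_0$. Hence $O'$ lies in the ball of radius $11\rho/c$ about $f$, together with $O_{B_0}$ if $B_0$ exists. So either $\diam J\le22\rho/c<\theta$, or every point of $J$ is within $15\rho/c<\theta$ of $B_0$. Both contradict freeness, which proves (1).

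For (2), intersect $J$ with the closed ball of radius $2\rho$ about $\xi$, and let $J'$ be the component containing $\xi$. Since $J$ is a continuum not contained in this ball, $J'$ reaches its boundary. Thus $\diam J'\ge2\rho$, and $J'$ is not contained in the open $(c\rho/3)$-neighborhood of a hole of diameter less than $\rho$. The point $\xi$ rules out the larger holes. Finally, $d_p(J',f)\ge\rho$.
\end{proof}

\section{Recurrence of the diagonal horospherical flow}\label{sec.rec}

Let $\F=\R$ or $\C$. A set $T\subset\F$ is \emph{$k$-thick} if for every $r>0$ it contains a point $z$ with $r\le|z|\le kr$. The aim of this section is the following theorem, in which $\La_2$ is allowed to be a circle.

\begin{theorem}\label{thm.rec}
There exist $k>1$ and a compact $\Delta(AM)$-invariant set $W\subset\X^*$ such that:
\begin{enumerate}
\item for every $x\in W$, the set $\T_W(x):=\{z\in\C:x\Delta(n_z)\in W\}$ is $k$-thick;
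\item for every $x\in\X^*$, there is an infinite set $Z(x)\subset\widehat\C$ such that $x\Delta(h)\in W$ whenever $h(0),h(\infty)\in Z(x)$.
\end{enumerate}
\end{theorem}

\subsection*{Captured vertices}
Fix a finite symmetric generating set of $\Ga_2$, and let $D$ be the largest distance by which a generator moves $o$. Set
$$d_0:=\diam_o\La_2,\qquad\varepsilon:=cd_0e^{-D}/8,\qquad C:=8/d_0.$$
Given $g\in G$, put $J=g\La_2$ and call the points of $g\Ga_2o$ \emph{vertices}. The vertices $g\gamma o$ and $g\gamma\sigma o$ are \emph{adjacent} if $\sigma$ is a generator. This defines a connected graph, and $\diam_pJ=d_0$ at each vertex $p$.

A hole $B$ \emph{captures} a vertex $p$ if every point of $J$ has $d_p$-distance less than $\varepsilon$ from $B$. A vertex is \emph{free} if no hole captures it, that is, if $J$ is $\varepsilon$-free at it.

\begin{lemma}\label{lem.capture}
The following hold.
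\begin{enumerate}
\item If $B$ and $B'$ capture equal or adjacent vertices, then $B=B'$.
\item If $B$ captures $q$, then in the Euclidean metric of any ball model,
$$\dist(q,B)\le C\min(1-|q|,\diam B).$$
\item A free vertex exists if and only if $g\in G^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be one of the two vertices. In the metric $d_p$, the set $J$ lies within $e^D\varepsilon=cd_0/8$ of each hole. So both holes have diameter at least $3d_0/4$, and their distance is at most $cd_0/4$. Lemma \ref{lem.sep} gives $B=B'$.

(2) There are $\zeta,\zeta'\in B$ with $d_q(\zeta,\zeta')\ge d_0/2$ and $|q-\zeta|\le|q-\zeta'|$. Substituting $|\zeta-\zeta'|\le2|q-\zeta'|$ in \eqref{eq.visual} gives $|q-\zeta|\le C(1-|q|)$. Substituting $1-|q|^2\le2|q-\zeta'|$ gives $|q-\zeta|\le C|\zeta-\zeta'|$.

(3) If $J\subset\ov B$, then $B$ captures every vertex. Conversely, if no vertex is free, then by (1) a single hole $B$ captures all of them. Each point of $J$ is a limit of vertices, so $J\subset\ov B$ by (2).
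\end{proof}

From a free vertex, we can reach another one while avoiding any three directions:

\begin{proposition}\label{prop.step}
There is $\alpha>0$ such that for every $L>0$ there is $L'\ge L$ with the following property. Let $g\in G^*$, let $p$ be a free vertex, and let $F\subset\widehat\C$ have at most three points. Then there is a free vertex $q$ such that $L\le d(p,q)\le L'$ and the ray from $p$ through $q$ ends at $d_p$-distance at least $\alpha$ from $F$.
\end{proposition}

\begin{proof}
We work in the ball model centered at $p$. Let $\theta=(c^2/150)^3\varepsilon$ and $\alpha=\theta/2$. Three applications of Lemma \ref{lem.avoid}(2), each with the largest allowed $\rho$, give a subcontinuum $J'\subset J$ that is $\theta$-free at $p$ and has distance at least $\theta$ from $F$.

Let $\rho\le c\theta/50$ be a small number, to be chosen in terms of $L$. By Lemma \ref{lem.avoid}(1), there is $\xi\in J'$ such that
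\begin{equation}\label{eq.small}
\text{every hole $B$ with $\dist(\xi,B)<c\rho/3$ has $\diam B<\rho$.}
\end{equation}
Choose a path of adjacent vertices $q_0,\dots,q_m=p$ with $(1+C)|q_0-\xi|<c\rho/3$. We may take $m\le m(\rho)$, a bound independent of $g$, $p$ and $\xi$. Indeed, the triple $(p,g\Ga_2o,J)$ is isometric to $(o,\Ga_2o,\La_2)$, and $\La_2$ is compact.

Let $q=q_j$ be the first free vertex on this path. If $j=0$, then $|q-\xi|\le\rho$. If $j>0$, then a single hole $B$ captures $q_0,\dots,q_{j-1}$. Lemma \ref{lem.capture}(2) at $q_0$ gives
$$\dist(\xi,B)\le|\xi-q_0|+C(1-|q_0|)<c\rho/3,$$
so $\diam B<\rho$ by \eqref{eq.small}. The same lemma at $q_{j-1}$ gives $\dist(q_{j-1},B)\le C\rho$, and therefore $|q_{j-1}-\xi|\le(C+2)\rho$.

In both cases, $q$ is within hyperbolic distance $D$ of a point $q'$ with $|q'-\xi|\le(C+2)\rho$. For $\rho$ small enough in terms of $L$, this implies $d(p,q)\ge L$ and $\big|q/|q|-\xi\big|\le\theta/2$. We take $L'=\max(L,m(\rho)D)$.
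\end{proof}

\subsection*{A tree of free vertices}
Fix $L\ge1+2\log(2/\alpha)$ so large that the following standard property holds. Any concatenation of geodesic segments of length at least $L$, whose angles $\phi$ satisfy $2\sin(\phi/2)\ge\alpha$, is a quasi-geodesic with uniform constants. Let $L'$ be given by Proposition \ref{prop.step}.

\begin{lemma}\label{lem.tree}
There is $R>0$ such that for every $g\in G^*$ there is an infinite compact set $Z\subset\widehat\C$ with the following property. If $\xi,\eta\in Z$ are distinct and $p$ lies on the geodesic $(\xi,\eta)$, then:
\begin{enumerate}
\item $p$ is within $R$ of a free vertex of depth at most $L'$;
\item for some $\zeta\in Z-\{\xi,\eta\}$, the point $p$ is within $R$ of both $(\zeta,\xi)$ and $(\zeta,\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whenever we apply Proposition \ref{prop.step} at a vertex $p$ lying in a horoball, we include the base point of that horoball in $F$. A move of length $\ell\ge L$, at angle $\phi$ to the direction of the base point, changes the signed depth in that horoball by
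$$-\log\big(e^{\ell}\sin^2(\phi/2)+e^{-\ell}\cos^2(\phi/2)\big)\le-\ell+2\log(2/\alpha)\le-1.$$
If the new vertex $q$ lies in a horoball not containing $p$, then $\dep(q)\le\ell$. Hence
\begin{equation}\label{eq.depth}
\dep(q)\le\max(\dep(p)-1,L').
\end{equation}
Starting from a free vertex, which exists by Lemma \ref{lem.capture}(3), we reach a free vertex of depth at most $L'$ in finitely many moves.

From this vertex we grow a trivalent tree, one edge at a time. To add an edge at $p$, we also include in $F$ the directions of the at most two edges already present at $p$. By \eqref{eq.depth}, all vertices of the tree are free and have depth at most $L'$. By the choice of $L$, the tree is quasi-isometrically embedded in $\H^3$ with uniform constants.

Let $Z$ be its limit set. By the Morse lemma, $(\xi,\eta)$ is at uniformly bounded Hausdorff distance from the corresponding line in the tree. So $p$ is uniformly close to a vertex of this line, which gives (1). For (2), let $\zeta$ be an end of the third branch at that vertex.
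\end{proof}

\subsection*{Proof of Theorem \ref{thm.rec}}
Let $\mathcal K_0$ be the set of $[g_1,g_2]\in\X$ such that, for $g=g_1g_2^{-1}$, the point $p=g_1o$ is a free vertex of depth at most $L'$. This set is closed, and it lies in $\X^*$. For such a point we have $g_2o\in\Ga_2o$. We also have $\diam_p\La_1\ge\varepsilon$, since otherwise one hole would contain the complement of a ball of radius less than $\varepsilon$, and would capture $p$. By \eqref{eq.thick}, $\mathcal K_0$ is compact. Hence so is
$$\mathcal K:=\{x\Delta(h):x\in\mathcal K_0,\ d(ho,o)\le R\}\subset\X^*.$$

Let $k=\max(2,e^R\sinh R)$. Following the definition of $\mathrm{RF}_k$ in \cite{MMO22}, let $W$ be the set of $x\in\X$ for which there is a closed set $T\subset\C$, containing $0$, such that for all $t\in T$,
\begin{equation}\label{eq.W}
T-t\text{ is $k$-thick}\qquad\text{and}\qquad x\Delta(n_tA)\subset\mathcal K.
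\end{equation}
These conditions pass to limits of pairs $(x,T)$, where closed subsets of $\C$ carry the compact Chabauty topology. So $W$ is a closed subset of $\mathcal K$. Scaling and rotating $T$ shows that $W$ is $\Delta(AM)$-invariant. If $T$ works for $x$ and $t\in T$, then $T-t$ works for $x\Delta(n_t)$. Thus $T\subset\T_W(x)$, which proves (1).

For (2), let $x=[g_1,g_2]\in\X^*$. Apply Lemma \ref{lem.tree} to $g_1g_2^{-1}$, and set $Z(x)=g_1^{-1}Z$. Given $h$ with $h(0),h(\infty)\in Z(x)$, let $T=h^{-1}Z(x)\cap\C$. The second condition of \eqref{eq.W} for $x\Delta(h)$ is Lemma \ref{lem.tree}(1).

To check the first, let $t\in T$ and $y>0$. By Lemma \ref{lem.tree}(2), there is $t'\in T$ such that the point $(t,y)\in\H^3$ is within $R$ of the geodesics $(t',\infty)$ and $(t',t)$. This implies
$$2ye^{-R}\le|t'-t|\le y\sinh R.$$
Hence $T-t$ is $k$-thick, and $x\Delta(h)\in W$. \qed

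\subsection*{Horocycles in the first factor}
Let $\mathcal F^*$ be the set of $y\in\Ga_1\ba G$ such that $\La_1(y)$ meets both open half-planes bounded by $\R$. We need the following consequence of Theorem \ref{thm.rec}; compare \cite{MMO22,BO22}.

\begin{corollary}\label{cor.rec}
There exist $k_1>1$ and a compact $A$-invariant set $W_1\subset\mathcal F^*$ such that:
\begin{enumerate}
\item for $y\in W_1$, the set $\{t\in\R:yu_t\in W_1\}$ is $k_1$-thick;
\item for $y\in\mathcal F^*$, there is $\xi\in\R$ such that $\{yu_\xi a_{-s}:s\ge0\}$ is bounded and all its accumulation points as $s\to\infty$ lie in $W_1$;
\item for $y\in W_1$, the set $\La_1(y)$ meets every horizontal line in $\C$.
\end{enumerate}
\end{corollary}

\begin{proof}
A round circle crosses a carpet if and only if the carpet meets both complementary disks. Indeed, a disk that misses the carpet lies in a hole. Conversely, if the circle lies in the closure of a hole $B$, then the connected set $\widehat\C-\ov B$ lies in one of the two disks, and the other disk lies in $B$.

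Apply Theorem \ref{thm.rec} with $\Ga_2$ replaced by a torsion-free cocompact lattice $\Theta<H$. Let $W_1$ be the projection of $W\cap((\Ga_1\ba G)\times(\Theta\ba H))$ to the first factor. By the previous paragraph, $W_1\subset\mathcal F^*$. For $x\in\X^*$ with second coordinate in $\Theta\ba H$, the sets $\T_W(x)$ and $Z(x)$ consist of endpoints of bounded geodesics, so they lie in $\La_2(x)=\widehat\R$. This gives (1).

For (2), let $x=(y,\Theta e)$ and choose $h\in H$ with $h(0),h(\infty)\in Z(x)$ and $\xi:=h(0)\neq\infty$. Then $yh\in W_1$. Since $h^{-1}u_\xi\in H$ fixes $0$, it equals $a_b\bar u$ with $b\in\R$ and $\bar u$ lower triangular and unipotent. Now $yu_\xi a_{-s}=yha_{b-s}(a_s\bar ua_{-s})$, and $a_s\bar ua_{-s}\to e$ as $s\to\infty$.

For (3), suppose that $\Im z$ is bounded above or below on $\La_1(y)\cap\C$. As $\La_1(ya_s)=e^{-s}\La_1(y)$, an accumulation point of $ya_s$ as $s\to\infty$ would lie in $W_1-\mathcal F^*$, which is empty. So $\La_1(y)$ has points on both sides of every horizontal line. Such a line cannot lie in a hole, and therefore meets $\La_1(y)$.
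\end{proof}

\section{Unipotent blowup}\label{sec.blow}

The arguments in this section are adapted from \cite{MMO17,LO19} and \cite[Section 9]{KL}. We give them in full, since we need them in two settings:
\begin{enumerate}
\item[(I)] $\mathbf G=G\times G$, $\mathbf\Gamma=\Ga_1\times\Ga_2$, $\F=\C$, $\mathbf u_z=\Delta(n_z)$, $\mathbf W=W$, and $P=\{(n_zb,b):z\in\C,\ b\in AM\}$;
\item[(II)] $\mathbf G=G$, $\mathbf\Gamma=\Ga_1$, $\F=\R$, $\mathbf u_z=u_z$, $\mathbf W=W_1$, and $P=AV$.
\end{enumerate}
Let $\mathbf U=\{\mathbf u_z:z\in\F\}$. In both settings, $P\cap\mathbf U$ is trivial and $P\mathbf U$ is the identity component of the normalizer of $\mathbf U$. For $y\in\mathbf W$, the set $\T(y)=\{z\in\F:y\mathbf u_z\in\mathbf W\}$ is thick, with a uniform constant.

\begin{lemma}\label{lem.poly}
Let $\mathbf U$ act linearly on a finite-dimensional normed $\F$-vector space, with matrix entries that are polynomials over $\F$ in $z$. Let $\omega_n\to\omega_0$, where $\omega_0$ is fixed by $\mathbf U$ and no $\omega_n$ is. Let $T_n\subset\F$ be $k$-thick and let $\delta>0$. After passing to a subsequence, there are $z_n\in T_n$ such that $\mathbf u_{-z_n}\omega_n$ converges to a $\mathbf U$-fixed vector $\omega$ with $0<\|\omega-\omega_0\|\le\delta$.
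\end{lemma}

\begin{proof}
The polynomials $Q_n(z)=\mathbf u_{-z}\omega_n-\omega_n$ are non-constant, have bounded degree, vanish at $0$, and tend to $0$ locally uniformly. So there are $r_n\to\infty$ with $\max_{|z|\le r_n}\|Q_n(z)\|=\delta$. Along a subsequence, $Q_n(r_n\zeta)$ converges to a non-zero polynomial $Q(\zeta)$.

Since $Q$ has finitely many zeros, there is $0<s\le1/k$ such that $Q$ does not vanish on $\{s\le|\zeta|\le ks\}$. Choose $z_n\in T_n$ with $s\le|z_n|/r_n\le ks$, and assume that $z_n/r_n\to\zeta$. For every $w\in\F$,
$$\mathbf u_{-w}\mathbf u_{-z_n}\omega_n=\omega_n+Q_n(z_n+w)\longrightarrow\omega_0+Q(\zeta).$$
The limit does not depend on $w$, so it is the required vector.
\end{proof}

A closed set $Y\subset\mathbf\Gamma\ba\mathbf G$ is \emph{$\mathbf U$-minimal relative to $\mathbf W$} if it meets $\mathbf W$ and $\ov{y\mathbf U}=Y$ for all $y\in Y\cap\mathbf W$. By Zorn's lemma, every closed $\mathbf U$-invariant set that meets $\mathbf W$ contains such a set.

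\begin{proposition}\label{prop.scatter}
If $Y$ is $\mathbf U$-minimal relative to $\mathbf W$, then there is a non-trivial one-parameter subgroup $\{\ell_t\}<P$ such that $Y\ell_t\subset Y$ for all $t\ge0$.
\end{proposition}

\begin{proof}
The set $S=\{\ell\in P:Y\ell\subset Y\}$ is a closed semigroup. It suffices to find non-trivial elements $\exp\beta_j\in S$ with $\beta_j\to0$. Indeed, $S$ then contains $\exp(t\beta)$ for all $t\ge0$, where $\beta$ is any accumulation point of $\beta_j/\|\beta_j\|$. Since $P$ normalizes $\mathbf U$, relative minimality shows that
\begin{equation}\label{eq.S}
\text{if $\ell\in P$, $y\in Y\cap\mathbf W$ and $y\ell\in Y$, then $\ell\in S$.}
\end{equation}

Fix $y\in Y\cap\mathbf W$. Choose $t_n\in\T(y)$ such that $|t_{n+1}-t_n|\to\infty$ and $y_n:=y\mathbf u_{t_n}$ converges. Write $y_{n+1}=y_ng_n$ with $g_n\to e$. The compact set $\mathbf W$ is invariant under a flow that contracts $\mathbf U$, so no non-trivial element of $\mathbf U$ fixes a point of $\mathbf W$. Hence $g_n\in\mathbf U$ would force $g_n=\mathbf u_{t_{n+1}-t_n}$, which is impossible for large $n$.

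If infinitely many $g_n$ normalize $\mathbf U$, their $P$-components are non-trivial, tend to $e$, and lie in $S$ by \eqref{eq.S}. So assume that no $g_n$ normalizes $\mathbf U$.

By Chevalley's theorem, $\mathbf U$ is the stabilizer of a vector $\omega_0$ in an algebraic representation of $\mathbf G$ over $\F$. The orbit $\mathbf G\omega_0$ is locally closed and homeomorphic to $\mathbf G/\mathbf U$. A vector $g\omega_0$ is $\mathbf U$-fixed exactly when $g$ normalizes $\mathbf U$. Apply Lemma \ref{lem.poly} to $\omega_n=g_n\omega_0$ and $T_n=\T(y_n)$, with $\delta$ small. We obtain $z_n\in\T(y_n)$ and $w_n\in\F$ such that
$$\mathbf u_{-z_n}g_n\mathbf u_{w_n}\to\ell\in P-\{e\},$$
where $\ell$ is as close to $e$ as we wish. Along a subsequence, $y_n\mathbf u_{z_n}\to y'\in Y\cap\mathbf W$. Then $y'\ell=\lim y_{n+1}\mathbf u_{w_n}\in Y$, and $\ell\in S$ by \eqref{eq.S}.
\end{proof}

\begin{proposition}\label{prop.curve}
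Let $E\subset G$ be a closed invariant set with an accumulation point in $G^*$. Then $E$ contains a smooth curve that passes through a point of $G^*$ with non-zero velocity.
\end{proposition}

\begin{proof}
The set $E'$ of accumulation points of $E$ is closed and invariant. Let $X'\subset X\subset\X$ correspond to $E'\subset E$. By Theorem \ref{thm.rec}(2), $X'$ meets $W$. Let $Y\subset X'$ be $\Delta(N)$-minimal relative to $W$, fix $y\in Y\cap W$, and set
$$\Sigma:=\{w\in\C:Y(n_w,e)\subset X\}.$$
Since $(n_w,e)$ commutes with $\Delta(N)$, we have $w\in\Sigma$ as soon as $y'(n_w,e)\in X$ for one $y'\in Y\cap W$.

We claim that $\Sigma$ contains non-zero numbers arbitrarily close to $0$. As $y\in X'$, there are non-zero $\omega_n\to0$ in $\mathfrak{sl}_2(\C)$ with $y(\exp\omega_n,e)\in X$. If infinitely many of them lie in $\operatorname{Lie}N$, the claim follows. Otherwise, apply Lemma \ref{lem.poly} to the adjoint action of $N$, whose space of fixed vectors is $\operatorname{Lie}N$. It gives $z_n\in\T_W(y)$ such that $\Ad(n_{-z_n})\omega_n$ converges to an arbitrarily small non-zero $\omega\in\operatorname{Lie}N$. The points
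$$y(\exp\omega_n,e)\Delta(n_{z_n})=y\Delta(n_{z_n})\,(\exp\Ad(n_{-z_n})\omega_n,e)\in X$$
accumulate at $y'(\exp\omega,e)$ for some $y'\in Y\cap W$. This proves the claim.

Let $\{\ell_t\}<P$ be given by Proposition \ref{prop.scatter} in setting (I). The group $P$ acts faithfully on $\C$ by affine maps, through its first coordinate. If $\ell_t=(n_zb,b)$ with $t\ge0$, and $w\in\Sigma$, then
$$Y(n_{z+b(w)},e)=Y\ell_t\,(n_w,e)\,\Delta(b^{-1})\subset X.$$
So $\ell_t(\Sigma)\subset\Sigma$ for $t\ge0$. The affine flow $\ell_t$ has at most one stationary point in $\C$. By the claim and the openness of $\X^*$, there is a non-stationary $w\in\Sigma$ with $y(n_w,e)\in\X^*$. Write $y=[g_1,g_2]$. For small $t>0$, the curve $t\mapsto g_1n_{\ell_t(w)}g_2^{-1}$ lies in $E\cap G^*$ and has non-zero velocity.
\end{proof}

\section{Expansion of curves}\label{sec.exp}

This section replaces the equidistribution of expanding curves, which is not available in our setting.

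\begin{theorem}\label{thm.curve}
Suppose that $\La_2$ is not a round circle. Let $E\subset G$ be a closed invariant set containing a smooth curve that passes through a point of $G^*$ with non-zero velocity. Then $E\supset G_\La$.
\end{theorem}

Let $X\subset\X$ correspond to $E$. We will expand twice, using the following lemma.

\begin{lemma}\label{lem.zoom}
Let $x\in\X$, and let $\varphi$ be a smooth map from a neighborhood of $0$ in $\R^j$ to $G$, with $\varphi(0)=e$ and $x(\varphi(\tau),e)\in X$ for all $\tau$. Let $\lambda:\R^j\to\C$ be the derivative at $0$ of $\tau\mapsto\varphi(\tau)(0)$. If $x'$ is an accumulation point of $x\Delta(a_{-s})$ as $s\to\infty$, then
$$x'(n_{\lambda(\tau)},e)\in X\qquad\text{for all }\tau\in\R^j.$$
\end{lemma}

\begin{proof}
For large $s$, the set $X$ contains $x\Delta(a_{-s})\,(a_s\varphi(e^{-s}\tau)a_{-s},e)$. The matrix $\varphi(e^{-s}\tau)$ is $I+O(e^{-s})$, and its upper right entry is $e^{-s}\lambda(\tau)+O(e^{-2s})$. Conjugation by $a_s$ multiplies this entry by $e^s$ and the lower left entry by $e^{-s}$. Hence $a_s\varphi(e^{-s}\tau)a_{-s}\to n_{\lambda(\tau)}$.
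\end{proof}

\subsection*{Proof of Theorem \ref{thm.curve}}
Consider the closed set
$$\mathcal Z:=\{x\in\X:x(U\times U)\subset X\}.$$
It is invariant under $U\times U$, $\Delta(A)$ and $\Delta(N)$.

\medskip
\noindent\emph{Step 1: $\mathcal Z$ meets $\X^*$.}
By hypothesis, there are $x\in\X^*$ and a curve $\varphi$ in $G$, with $\varphi(0)=e$ and $\varphi'(0)\ne0$, such that $x(\varphi(t),e)\in X$. The vector field $\varphi'(0)$ on $\widehat\C$ has at most two zeros. Choose $h\in G$ such that $h(0),h(\infty)\in Z(x)$ and $h(0)$ is not a zero. Then $t\mapsto h^{-1}\varphi(t)h(0)$ has non-zero derivative at $t=0$. After multiplying $h$ on the right by an element of $M$, this derivative is real.

Since $x\Delta(h)\in W$, Lemma \ref{lem.zoom} applied to $x\Delta(h)$ and $h^{-1}\varphi h$ gives $x'\in W$ with $x'(U\times\{e\})\subset X$. As $X$ is $\Delta(U)$-invariant, $x'\in\mathcal Z$.

\medskip
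\noindent\emph{Step 2: $\mathcal Z$ contains a point $(y_1,y_2)$ with $y_1\in W_1$.}
Let $x\in\mathcal Z\cap\X^*$. Let $b_-$ and $b_+$ be the infimum and supremum of $\Im z$ on $\La_1(x)\cap\C$. Each of the half-planes $\{\Im z>b_+\}$ and $\{\Im z<b_-\}$ is empty or lies in a hole of $\La_1(x)$ whose closure contains $\infty$. There is at most one such hole. Since $\La_2(x)$ crosses $\La_1(x)$, it must meet the open set $\{b_-<\Im z<b_+\}$. Choose a loxodromic point $\eta\in\La_2(x)$ in this set.

The point $(x_1,x_2):=x\Delta(n_\eta)$ lies in $\mathcal Z$. We have $x_1\in\mathcal F^*$, and $\{x_2a_{-s}:s\ge0\}$ is bounded. Let $\xi\in\R$ be given for $x_1$ by Corollary \ref{cor.rec}(2). The points $(x_1u_\xi a_{-s},x_2a_{-s})$ lie in $\mathcal Z$, and any accumulation point as $s\to\infty$ is as required.

\medskip
\noindent\emph{Step 3: scattering in the first factor.}
Let $Y\subset\ov{y_1U}$ be $U$-minimal relative to $W_1$, and let $y\in Y\cap W_1$. Then $Y\times\{y_2\}\subset\mathcal Z$. By Proposition \ref{prop.scatter} in setting (II), there is a non-trivial one-parameter subgroup $\{\ell_t\}<AV$ such that
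\begin{equation}\label{eq.family}
(y\ell_tu_r,y_2)\in X\qquad\text{for all }t\ge0,\ r\in\R.
\end{equation}
This subgroup is either $V$ or a conjugate of $A$ by an element of $V$. So, for some real $b\neq0$ and $s_0$,
$$\ell_t(z)=z+ibt\qquad\text{or}\qquad\ell_t(z)=is_0+e^{bt}(z-is_0).$$

As $\La_2$ is connected and is not a circle, it is not contained in a circle. Hence there is a loxodromic point $\eta\in\La_2(y_2)\cap\C$, which in the second case we choose with $\Im\eta\ne s_0$. Then $t\mapsto\Im\ell_t(\eta)$ has nowhere vanishing derivative. Consequently,
$$(t,r)\mapsto\ell_tu_r(\eta)$$
is a diffeomorphism from $(0,\infty)\times\R$ onto an open horizontal strip or half-plane. By Corollary \ref{cor.rec}(3), this open set meets $\La_1(y)$. It therefore contains a loxodromic point $\ell_{t_0}u_{r_0}(\eta)$ of $\La_1(y)$.

\medskip
\noindent\emph{Step 4: a horosphere in $X$.}
Put $\psi=\ell_{t_0}u_{r_0}n_\eta$ and
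$$x=(y\psi,\,y_2n_\eta),\qquad\varphi(t,r)=\psi^{-1}\ell_{t_0+t}u_{r_0+r}n_\eta.$$
By \eqref{eq.family}, $x(\varphi(t,r),e)\in X$ for small $(t,r)$. By Step 3, the derivative of $(t,r)\mapsto\varphi(t,r)(0)$ at the origin is onto $\C$. Moreover, $0$ is a loxodromic point of both $\La_1(x)$ and $\La_2(x)$. So $x\Delta(a_{-s})$ is bounded for $s\ge0$, and it has an accumulation point $x'$ with $x'\Delta(A)$ bounded.

Lemma \ref{lem.zoom} gives $x'(N\times\{e\})\subset X$, and hence $x'(N\times N)\subset X$. Applying Theorem \ref{thm.ferte} to each factor, we see that $X$ contains every $x''\in\X$ with $\infty\in\La_1(x'')\cap\La_2(x'')$. Every $\Delta(G)$-orbit in $\X_\La$ contains such a point. Therefore $X\supset\X_\La$. \qed

\section{The closed or dense dichotomy}\label{sec.dich}

Fix a compact set $\widetilde W\subset G\times G$ whose image in $\X$ is $W$, and let
$$\mathcal Q:=\{g_1g_2^{-1}:(g_1,g_2)\in\widetilde W\}.$$
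This is a compact subset of $G^*$. By Theorem \ref{thm.rec}(2), it meets every double coset in $G^*$.

\begin{lemma}\label{lem.stab}
If $g\in G^*$ and $\Ga_1g\Ga_2$ is closed in $G^*$, then $\Ga_1\cap g\Ga_2g^{-1}$ is non-elementary. The set of such $g$ is countable.
\end{lemma}

\begin{proof}
The double coset is countable, homogeneous and locally closed, so it is discrete by Baire's theorem. Hence it meets $\mathcal Q$ in a finite set. Let $\Ga'=\Ga_1\cap g\Ga_2g^{-1}$ and $x=[e,g^{-1}]$.

If $h(0),h(\infty)\in Z(x)$, there are $\gamma_j\in\Ga_j$ with $(\gamma_1h,\gamma_2g^{-1}h)\in\widetilde W$. Then $\gamma_1g\gamma_2^{-1}\in\mathcal Q$, and this element determines the coset $\gamma_1\Ga'$. So all such $h$ lie in a fixed compact set modulo $\Ga'$. It follows that the geodesics joining points of $Z(x)$ stay at bounded distance from $\Ga'o$. The limit set of $\Ga'$ thus contains the infinite set $Z(x)$, and $\Ga'$ is non-elementary.

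A non-elementary group has trivial centralizer in $G$. So $g$ is determined by two elements of $\Ga_2$ and their conjugates in $\Ga_1$, which leaves countably many possibilities.
\end{proof}

\subsection*{Proof of Theorems \ref{thm.diag} and \ref{thm.main}}
Let $E\subset G$ be closed and invariant. Proposition \ref{prop.curve} and Theorem \ref{thm.curve} show that
\begin{equation}\label{eq.key}
\text{if $E$ has an accumulation point in $G^*$, then $E\supset G_\La$.}
\end{equation}
If $E$ has no such point, then every subset of $E\cap G^*$ is closed and discrete in $G^*$. In particular $E\cap\mathcal Q$ is finite, so $E\cap G^*$ is a finite union of double cosets. This proves Theorem \ref{thm.diag}.

Theorem \ref{thm.main} follows by taking $E=\ov{\Ga_1g\Ga_2}\subset G_\La$ and using Lemma \ref{lem.stab}. Its two cases exclude each other because $G^*$ is open. \qed

\medskip
Corollary \ref{cor.full} is the special case $G^*=G$.

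\subsection*{Proof of Corollary \ref{cor.arith}}
If $g$ commensurates $\Ga_0$, then $\Ga_0g\Ga_0$ is a finite union of cosets of $\Ga_0$. So $\Ga_1g\Ga_2$ is closed and discrete.

Conversely, suppose that $\ov{\Ga_1g\Ga_2}\neq G_\La$. Then $\Ga'=\Ga_2\cap g^{-1}\Ga_1g$ is non-elementary. Let $\mathcal A\subset\operatorname M_2(\C)$ be the invariant quaternion algebra of $\Ga_0$. The squares of elements of $\Ga'$ generate an irreducible group, which spans $\mathcal A$ over the invariant trace field. The same holds for $g\Ga'g^{-1}$. Hence $g\mathcal Ag^{-1}=\mathcal A$. By the Skolem--Noether theorem, $g$ lies in the image of $\mathcal A^\times$, which is the commensurator of $\Ga_0$ \cite[Section 8.4]{MR}. \qed

\section{The classification for round limit sets}\label{sec.round}

We now prove Theorem \ref{thm.round}, so both groups are geometrically finite and both limit sets are round carpets. The boundaries of the convex cores are then compact and totally geodesic \cite[Section 3]{KL}. Thus the stabilizer of each hole acts cocompactly on it.

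We use the following case of Ratner's orbit closure theorem \cite{Ra}. Let $\Theta_1,\Theta_2<H$ be cocompact lattices. In $(\Theta_1\ba H)\times(\Theta_2\ba H)$:
\begin{itemize}
\item every $\Delta(H)$-orbit is closed or dense;
\item the closure of a $\Delta(U)$-orbit is the whole space, or a closed orbit of $\{(h,u^{-1}hu):h\in H\}$ for some $u\in U$.
\end{itemize}

Let $\D^+$ and $\D^-$ be the upper and lower half-planes, and let $g\in G_\La-G^*$. Then $g\La_2\subset\ov{B_1}$ for a hole $B_1$ of $\La_1$. The disk $\widehat\C-\ov{B_1}$ lies in $gB_2$ for a hole $B_2$ of $\La_2$. Choose $g_1,g_2\in G$ with $g_1\D^+=B_1$ and $g_2\D^-=B_2$, and write $g=g_1\kappa g_2^{-1}$. Then $\kappa\D^+\subset\D^+$, and $\kappa\widehat\R$ meets $\widehat\R$ because $g\in G_\La$. So $\kappa\D^+$ is $\D^+$ or a horodisk in it. In other words,
\begin{equation}\label{eq.normal}
g=g_1\kappa g_2^{-1}\qquad\text{with}\qquad\kappa\in H\cup Hn_iH=\ov{Hn_iH}.
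\end{equation}
The groups $\Theta_j:=H\cap g_j^{-1}\Ga_jg_j$ are cocompact lattices in $H$.

\begin{proposition}\label{prop.boundary}
If $g\in G_\La-G^*$, then (1) or (2) of Theorem \ref{thm.round} holds.
\end{proposition}

\begin{proof}
Suppose that $\gamma_ng\gamma_n'$ converges, with $\gamma_n\in\Ga_1$ and $\gamma_n'\in\Ga_2$. The disks $\gamma_n\ov{B_1}\supset\gamma_ng\gamma_n'\La_2$ have diameters bounded below, so only finitely many occur. Taking inverses, the same holds for the disks $\gamma_n'^{-1}\ov{B_2}$. Hence
$$\ov{\Ga_1g\Ga_2}=\Ga_1g_1\,\ov{\Theta_1\kappa\Theta_2}\,g_2^{-1}\Ga_2.$$
If $\kappa\in H$, Ratner's theorem gives (1), or (2) with $S=H$.

Let $\kappa=h_1n_ih_2^{-1}$ with $h_1,h_2\in H$. The map $(h,h')\mapsto hn_ih'^{-1}$ identifies $(H\times H)/\Delta(U)$ with $Hn_iH$. If the $\Delta(U)$-orbit of $[h_1,h_2]$ is dense, we obtain (2) with $S=H\cup Hn_iH$.

Otherwise, let $u$ be given by Ratner's theorem, and put $h_3=h_2u^{-1}$ and $n_w=n_iu^{-1}$. Then $\Theta_1h_1h_3^{-1}\Theta_2$ is closed, and
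$$\ov{\Theta_1\kappa\Theta_2}\cap Hn_iH=\Theta_1h_1\{hn_wh^{-1}:h\in H\}h_3^{-1}\Theta_2.$$
It remains to find the limit points of this set in $H$. Each of its elements is represented by a matrix $\mu+w\nu$, where $\mu$ and $\nu$ are real and $\mu$ represents an element of $\Theta_1h_1h_3^{-1}\Theta_2$. If such matrices converge to a real matrix, then $\nu\to0$ because $\Im w\neq0$. So the limit lies in $\Theta_1h_1h_3^{-1}\Theta_2$. Every point of the latter set is such a limit, since $a_{-s}n_wa_s\to e$. Replacing $g_1$ and $g_2$ by $g_1h_1$ and $g_2h_3$, we obtain (2) with the remaining choice of $S$.
\end{proof}

\begin{proposition}\label{prop.closed}
Let $E\subset G$ be closed and invariant. If $E\cap G^*$ accumulates at a point outside $G^*$, then $E\supset G_\La$.
\end{proposition}

\begin{proof}
Write the accumulation point as in \eqref{eq.normal}, and let $g_1\kappa_ng_2^{-1}\in E\cap G^*$ with $\kappa_n\to\kappa$. By the crossing condition, $\kappa_n\D^+$ meets $\D^-$. For large $n$, so does $\kappa_n\D^-$. Hence the circle $\kappa_n\widehat\R$ meets $\D^-$.

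Since $H$ acts transitively on unit tangent vectors of $\D^-$, we can move this oriented circle so that it passes through $-i$ in the positive horizontal direction. This gives $h_n,h_n'\in H$ and $r_n\in\R$ with
$$\kappa_n=h_n\,n_{-i}\begin{pmatrix}1&0\\ir_n&1\end{pmatrix}h_n'.$$
The continuous function $\iota(\kappa)=\frac12\operatorname{tr}(\kappa\bar\kappa^{-1})$ is $H$-invariant on both sides, and it equals $1$ on $H\cup Hn_iH$. A computation gives $\iota(\kappa_n)=1+2r_n$, so $r_n\to0$. By the cocompactness of $\Theta_1$ and $\Theta_2$, the set $E$ contains $g_1\kappa'g_2^{-1}$ for some $\kappa'=hn_{-i}h'$ with $h,h'\in H$.

We note that $g_1Hn_{-i}Hg_2^{-1}\subset G^*$. Indeed, for $\kappa''\in Hn_{-i}H$, the set $\kappa''g_2^{-1}\La_2$ contains the horocycle $\kappa''\widehat\R$ of $\D^-$. A hole of $g_1^{-1}\La_1$ whose closure contained this horocycle would touch the hole $\D^+$ and differ from it, which is impossible.

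Choose $s_n\to\infty$, distinct $\theta_n\in\Theta_1$, and $\theta_n'\in\Theta_2$ such that $\theta_nhu_{s_n}$ and $u_{-s_n}h'\theta_n'$ converge in $H$. Then
$$\theta_n\kappa'\theta_n'=(\theta_nhu_{s_n})\,n_{-i}\,(u_{-s_n}h'\theta_n')$$
converges in $Hn_{-i}H$. These elements are distinct, because they map $\widehat\R$ to the horocycles $\theta_n\kappa'\widehat\R$, and no non-trivial element of $\Theta_1$ preserves a horocycle. So $E$ has an accumulation point in $G^*$, and \eqref{eq.key} applies.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.round}}
Suppose first that $g\notin G_\La$ and that $\gamma_ng\gamma_n'$ converges. The points $\gamma_n^{-1}o$ and $g\gamma_n'o$ stay at bounded distance from each other. They remain in a compact set, since otherwise they would accumulate at a point of $\La_1\cap g\La_2$. Hence $\Ga_1g\Ga_2$ is closed.

The case $g\in G_\La-G^*$ is Proposition \ref{prop.boundary}. Finally, let $g\in G^*$ and suppose that (3) fails. By Theorem \ref{thm.main}, $\Ga_1g\Ga_2$ is closed in $G^*$. By Proposition \ref{prop.closed}, it has no accumulation point outside $G^*$. Therefore it is closed in $G$. \qed

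\end{document}
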